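\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Mk{\Bbbk} \def\mZ{\mathbb Z} \def\mP{\mathbb P}
\def\La{\Lambda} \def\la{\lambda} \def\ka{\kappa}
\def\al{\alpha} \def\be{\beta} \def\Om{\Omega}
\def\kA{\mathcal A} \def\fB{\mathbf b}
\def\sh#1{\langle#1\rangle}
\def\sHom{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\pam}{par}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Derived tame algebras and their families}
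\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We describe all derived tame finite dimensional algebras over an algebraically closed field. A connected algebra is derived tame if and only if either it is derived equivalent to a hereditary algebra of Dynkin or Euclidean type or to a tubular algebra, or its trivial extension is derived equivalent to an algebra that degenerates to the trivial extension of a gentle algebra. We deduce that derived tameness is an open condition in families of algebras, as Drozd conjectured.
\end{abstract}
\maketitle

A finite dimensional algebra over an algebraically closed field is either derived tame or derived wild \cite{bd}. Drozd \cite{dr} proved that the numbers of parameters of complexes are upper semi-continuous in families of algebras. Hence the derived wild members of a family form a countable union of closed subsets, and he conjectured that this union is closed \cite[Conjecture 4.5]{dr}. The difficulty is that derived tameness consists of infinitely many conditions, and the algebras that satisfy them have been determined only in special classes. These include tree algebras \cite{br,ge2}, algebras with at most two simple modules \cite{bdf}, Nakayama algebras \cite{bgv} and, most recently, monomial algebras \cite{fx}. The main examples are the gentle algebras \cite{bm} and their deformations, which are related to orbifold surfaces \cite{bsw}.

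In this article we treat all algebras, with no restriction on the characteristic, the global dimension or the number of simple modules. Let $T(A)=A\ltimes DA$ be the trivial extension of a connected algebra $A$. We prove that $A$ is derived tame exactly in two cases: $A$ is piecewise hereditary of Dynkin, Euclidean or tubular type, or $T(A)$ is derived equivalent to an algebra that degenerates to $T(B)$ with $B$ gentle (Theorem \ref{61}). The algebras $T(B)$ are the Brauer graph algebras of multiplicity one \cite{sch}. In both cases tameness is witnessed by a finite amount of data, and Drozd's conjecture follows (Theorem \ref{62}).

The proof takes place in the graded derived equivalence class of $T(A)$. Apart from the Dynkin case, some algebra in this class has an idempotent subalgebra with one or two vertices whose modules are Kronecker modules. We call it a core. Counting parameters against syzygies over the core shows that the remaining vertices are arranged in semichains. Mutation then gives a normal form, which carries a filtration with an explicit associated graded algebra. Several ingredients come from elsewhere. The passage from $A$ to $T(A)$ is known for finite global dimension \cite{gk}; our proof of it uses Pyasetskii's duality \cite{py}. The use of generic two-term complexes is in the spirit of \cite{ply}. A Hermitian matrix like that of Proposition \ref{21} is used for monomial algebras in \cite{fx}, and the matrix description of skew-gentle algebras is taken from \cite{bud}.

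\section{Numbers of parameters}\label{s1}

Algebras are finite dimensional over an algebraically closed field $\Mk$, modules are finitely generated right modules, and $D=\Hom_\Mk(-,\Mk)$. Tame includes representation finite. An algebra \emph{degenerates} to another one if the latter lies in the closure of its orbit in the variety of algebra structures.

Let an algebraic group act on a variety $Z$, and let $Z_i$ be the union of the orbits of dimension at most $i$. The \emph{number of parameters} is $\pam Z=\max_i(\dim Z_i-i)$. It is also the greatest dimension of a locally closed subset that meets every orbit in a finite set. This gives two standard facts.
\begin{itemize}
\item[(N1)] If a subvariety $Y$ meets every orbit in dimension at most $c$, then $\pam Z\ge\dim Y-c$.
\item[(N2)] If a map $Z\to Z'$ is regular on the pieces of a finite stratification, and the preimage of each orbit is contained in finitely many orbits, then $\pam Z\le\pam Z'$.
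\end{itemize}
All our stabilizers are open subsets of linear spaces of endomorphisms. So the tangent space of an orbit is the image of the Lie algebra.

\begin{defin}
An algebra $\La$ graded by an abelian group is \emph{tame} (as a graded algebra) if for every finite set of degrees there is a constant $C$ such that the graded modules of dimension $n$ concentrated in these degrees depend on at most $Cn$ parameters.
\end{defin}

For the trivial grading this is the usual notion \cite{d0}. By (N2), applied to presentations and cokernels, it is equivalent to ask for a linear bound for the action of $\Aut P\times\Aut Q$ on the degree zero maps $Q\to P$. Here $P,Q$ are graded projective modules generated in a fixed finite set of degrees.

We use the similar criterion for derived tameness. Let $\pam(\fB,A)$ be the number of parameters of minimal complexes of free $A$-modules with ranks $\fB=(b_n,\dots,b_m)$, and put $|\fB|=\sum b_i$. By \cite[Proposition 4.2]{dr} and the dichotomy \cite{bd}, if $A$ is derived tame then
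\begin{equation}\label{e11}
\pam(\fB,A)\le|\fB|\dim A\quad\text{for all }\fB,
\end{equation}
and otherwise $\pam(c\fB,A)\ge c^2$ for some $\fB$ and all $c$. Contractible summands do not affect parameters. So $A$ is derived tame if and only if, for each fixed length, the number of parameters of complexes of projective modules is bounded linearly in their total rank.

\begin{lemma}\label{11}
Tameness of a graded algebra $\La$ passes to its graded quotients, to $e\La e$ for a homogeneous idempotent $e$, and to every refinement of the grading.
\end{lemma}
\begin{proof}
Use modules for quotients and presentations for $e\La e$. For a refinement we apply Richardson's argument. Let $Z'\subseteq Z$ be the varieties of modules for the finer and the coarser grading, and let $M\in Z'$. The tangent space of the coarse orbit of $M$ is graded, and its part of degree zero is the tangent space of the fine orbit. Hence each fine orbit is open in the intersection of $Z'$ with the coarse orbit. There are thus finitely many of them, and (N2) applies.
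\end{proof}

The \emph{standard grading} of $T(A)$ has $A$ in degree $0$ and $DA$ in degree $1$.

\begin{prop}\label{12}
An algebra $A$ is derived tame if and only if $T(A)$ with the standard grading is tame.
\end{prop}
\begin{proof}
Take projective $A$-modules $P_j,Q_j$ $(j\in\mZ)$, almost all zero, and put $R=\prod_j\End P_j\times\End Q_j$. For $d=(d_j:Q_j\to P_j)$ let
\[
V(d)=\{(u_j:P_j\to Q_{j+1})\mid u_jd_j=0,\ d_{j+1}u_j=0\}.
\]
Complexes $\dots\to Q_j\to P_j\to Q_{j+1}\to\dots$ are the pairs $(d,u)$ with $u\in V(d)$. Their isomorphism classes are the orbits of $R^\times$.

Let $\tilde P=\bigoplus P_j\otimes_AT(A)$, with the $j$th summand generated in degree $j$, and define $\tilde Q$ likewise. A degree zero map $\tilde Q\to\tilde P$ consists of some $d$ and a linear form on $\prod\Hom(P_j,Q_{j+1})$. The group $\Aut\tilde P\times\Aut\tilde Q$ is an extension of $R^\times$ by a unipotent group. The latter adds to this form arbitrary linear forms in the products $u_jd_j$ and $d_{j+1}u_j$. So the isomorphism classes of such maps are the $R^\times$-orbits of the pairs $(d,\xi)$ with $\xi\in DV(d)$.

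In both problems, stratified by $\dim V(d)$, the number of parameters plus $\dim R$ is the dimension of a set of triples $(d,g,u)$ or $(d,g,\xi)$. Here $g\in R$ commutes with $d$, and $u$ (respectively $\xi$) lies in the kernel of the operator $u\mapsto gu-ug$ on $V(d)$ (respectively of its transpose). These two kernels have the same dimension for every $(d,g)$. Hence the two numbers of parameters are equal.
\end{proof}

\section{Graded symmetric algebras}\label{s2}

We call a basic $\mZ$-graded algebra $\La$ \emph{$1$-symmetric} if it has a symmetrizing form $t$ that vanishes outside $\La_1$. Negative degrees are allowed. If such an algebra is concentrated in degrees $0$ and $1$, it is $T(\La_0)$ with the standard grading.

Let $e_y$ $(y\in I)$ be a complete set of primitive orthogonal idempotents of degree zero. We call the elements of $I$ \emph{vertices} and write $\La(y,z)=e_y\La e_z$. The numbers $c(y,z)=\dim\La(y,z)$ define a symmetric bilinear form $c$ on $\mZ^I$. For $F\subseteq I$ put $e_F=\sum_{z\in F}e_z$ and $\La_F=e_F\La e_F$. For $y\notin F$ put $\La(y,F)=e_y\La e_F$. This $\La_F$-module is killed by the socle, so it has no projective summands.

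The \emph{class} of $\La$ consists of the basic algebras $\bigoplus_j\Hom(U,U\sh j)$, where $U$ is a tilting complex of graded projective modules and $\sh j$ is the shift of grading. In particular we may shift the projective modules $e_y\La$ independently. By Rickard \cite{ri1,ri2}, derived equivalence preserves symmetry and yields a stable equivalence given by a bimodule that is projective on both sides. His constructions are homogeneous (cf.\ \cite{ro}). So all members of the class are $1$-symmetric and have equivalent graded stable categories. By (N2), applied to the tensor product with this bimodule, \emph{all members are tame if one is}.

We mostly use the following tilting complexes \cite{ai}. Fix $F\subseteq I$. For $y\notin F$ let $s_y\in\mZ^F$ be the top of $\La(y,F)$. Its projective cover induces a map $\bigoplus_{z\in F}(e_z\La)^{s_y(z)}\to e_y\La$. These two-term complexes, with the source in degree zero, together with $e_F\La$ form a tilting complex. Passing to its endomorphism algebra is called \emph{mutation relative to $F$}. It keeps $\La_F$ and replaces each $y\notin F$ by a vertex $y'$. The module $\La(y,F)$ is replaced by its syzygy $\Om\La(y,F)$, and the new form $c$ is the old one evaluated on $F$ and on the vectors
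\[
y'=s_y-y.
\]
The dual construction gives $\Om^{-1}$ instead of $\Om$.

For the rest of Sections \ref{s2}--\ref{s5}, $\La$ is a tame $1$-symmetric algebra.

\begin{prop}\label{21}
The form $c$ is positive semidefinite. More generally, let $\La$ have a second $\mZ$-grading, compatible with the first, such that the $e_y$ have degree $0$ and $t$ vanishes outside degree $0$. Let $c_q(y,z)$ be the Poincar\'e polynomial of $\La(y,z)$ for this grading. Then the Hermitian matrix $c_q$ is positive semidefinite for every $q\in\mathbb C$ with $|q|=1$.
\end{prop}
\begin{proof}
Write $a\in\mZ^I$ as the difference of the classes of projective modules $P$ and $Q$. Consider graded two-term complexes
\[
X:\quad\bigoplus_{j=1}^LQ\sh j^m\longrightarrow\bigoplus_{j=1}^LP\sh j^m,
\]
and put $\varepsilon(X,X')=\dim\Hom(X,X'[1])$ in the graded homotopy category. The number $\varepsilon(X,X)$ is the codimension of the orbit of $X$. So it is at most $C_Lm$ for generic $X$, and by semi-continuity $\varepsilon(X,X')\le C_Lm$ for a generic pair.

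The Serre functor $\nu$ of this category shifts the grading by one. The terms of $\nu X$ arise from those of $X$ by deleting the summands for one value of $j$ and adding those for another. This changes $\varepsilon$ by at most $Cm^2$, with $C$ independent of $L$ and $m$. Hence for a generic pair
\[
\dim\Hom(X,X'[-1])=\varepsilon(X',\nu X)\le C_Lm+Cm^2 .
\]
The Euler characteristic of $\Hom^\bullet(X,X')$ is therefore at least $-2C_Lm-Cm^2$. It equals $m^2(Lc(a,a)+O(1))$. Letting first $m$ and then $L$ tend to infinity gives $c(a,a)\ge0$.

The second grading modulo $n$ defines a covering of $\La$ with vertices $I\times\mZ/n$. It is $1$-symmetric, and tame by Lemma \ref{11}. Its form is the orthogonal sum of the $c_q$ with $q^n=1$. The roots of unity are dense in the circle, which proves the second assertion.
\end{proof}

\begin{prop}\label{22}
Each algebra $\La(y,y)$ is either $\Mk[s]/(s^2)$ or $\Mk[\al,\be]/(\al^2,\be^2)$. In the second case $\al,\be$ can be chosen homogeneous, with $\deg\al+\deg\be=1$ and $t(\al)=t(\be)=0$.
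\end{prop}
\begin{proof}
The local algebra $E=\La(y,y)$ is tame and has its socle in degree $1$. Choose minimal homogeneous generators. If there is just one, then $E=\Mk[s]/(s^2)$. If there are three or more, then $E$ has a $\mZ^3$-graded quotient whose graded modules include the representations of a $3$-regular bipartite quiver. This contradicts Lemma \ref{11}.

So let there be two generators $\al,\be$, of degrees $a,b$. The socle is spanned by a word of length $k\ge2$ and degree $1$. Hence $a\ne b$, and this word is not a power of a generator. Since $2a$, $a+b$, $2b$ are distinct, $\bar E=E/\rad^3E$ is $\mZ^2$-graded.

Suppose that $\al^2$ and one of $\al\be,\be\al$ are non-zero in $\bar E$. Then $\bar E$ maps onto the algebra with $\rad^3=0$, $\be^2=0$ and one linear relation between $\al\be$ and $\be\al$ (cf.\ \cite{rl}). Consider the following dimension vector on $\mZ^2$. It is $3$ at $(0,0)$ and $(1,1)$, and it takes the values $6,5,4,3,2,1$ along each of the two zigzags
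\begin{gather*}
(1,0),\ (2,0),\ (2,-1),\ (3,-1),\ (3,-2),\ (4,-2);\\
(0,1),\ (-1,1),\ (-1,2),\ (-2,2),\ (-2,3),\ (-3,3).
\end{gather*}
Its support carries only one relation, from $(0,0)$ to $(1,1)$, and its Tits form is $200-212+9=-3$. So its $m$th multiple depends on at least $3m^2$ parameters, a contradiction. The same holds for $\be^2$ in place of $\al^2$.

If $\al\be=\be\al=0$ in $\bar E$, the socle is spanned by a power of a generator, which is impossible. Therefore $\al^2,\be^2\in\rad^3E$, and the socle is spanned by an alternating word $w$ of length $k$, with $\rad^{k+1}E=0$. If $k$ is odd, a cyclic rotation of $w$ contains a square, so $t(w)=0$, which is absurd. Thus $\frac k2(a+b)=1$, so $k=2$, and $\al\be=\be\al$ by symmetry. Adding a multiple of $\al\be$ to a generator of degree $1$ gives $t(\al)=t(\be)=0$.
\end{proof}

We call $y$ \emph{short} if $c(y,y)=2$ and \emph{long} if $c(y,y)=4$. Two distinct short vertices satisfy $c(y,z)\le2$. We call them \emph{parallel} if $c(y,z)=2$.

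We also use Happel's theorem \cite{ha}: $D^b(\mathrm{mod}\,A)$ embeds fully in the graded stable category of $T(A)$, and the embedding is an equivalence if $A$ has finite global dimension.

\begin{prop}\label{23}
Let $\La$ be connected, and suppose that no member of its class has long or parallel vertices. Then the class contains $T(H)$ with the standard grading, where $H$ is hereditary of Dynkin type.
\end{prop}
\begin{proof}
Join $y\ne z$ by an edge if $c(y,z)=1$. We first show that, in every member, $\La(y,F)$ is zero or indecomposable whenever $F$ is connected. Take a counterexample with $|F|$ minimal, and write the module as a sum of two non-zero summands. Their supports are disjoint. By minimality $F$ is a shortest path $u_1,\dots,u_k$ between the supports, and $\La(y,F)$ is the sum of the simple modules at $u_1$ and $u_k$. Mutation relative to $F$ replaces it by the sum of two modules with supports $\{u_1,u_2\}$ and $\{u_{k-1},u_k\}$. If $k\le3$ the supports meet, which gives parallel vertices. If $k\ge4$, restriction to $u_2,\dots,u_{k-1}$ gives a smaller counterexample.

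Next, suppose that $\La_F=T(B)$ with the standard grading, that $B$ is derived equivalent to a hereditary algebra, and that $B'$ is derived equivalent to $B$. We claim that $T(B')$ is an idempotent subalgebra of a member of the class. By \cite{hrs}, $B$ and $B'$ are linked by a chain of two-term tilting complexes, so we may assume that $B'=\End U$ for one such complex $U$. The induced complex over $T(B)$ is tilting with endomorphism algebra $T(B')$ \cite{ri1}. Induced further to $\La$, it is a two-term complex with no self-extensions. Its Bongartz completion is a tilting complex, because $\La$ is symmetric \cite{aih}. This proves the claim.

Now choose a member and a largest $F$ such that $\La_F=T(H)$ with $H$ connected hereditary of Dynkin type. Suppose that $F\ne I$, and take $y\notin F$ with $\La(y,F)\ne0$. This module is indecomposable, so by Happel's theorem it is a power of $\Om$ applied to an $H$-module $M$. After mutations we may assume that it is $M$. Then $\La_{F\cup\{y\}}=T(H[M])$, where $H[M]$ is the one-point extension.

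Some derived equivalence takes $M$ to a projective module over a reorientation of $H$, and it extends to the one-point extensions \cite{bl}. So $H[M]$ is derived equivalent to the path algebra $H'$ of a tree, and by the claim $T(H')$ occurs in a member of the class. By maximality the tree is not Dynkin, so it contains a Euclidean subtree. The path algebra of the subtree is derived equivalent to a canonical algebra \cite{rt}, in which the space of paths from the source to the sink has dimension $2$. By the claim some member has parallel vertices, a contradiction.
\end{proof}

\section{Cores}\label{s3}

From now on $\La$ is connected and Proposition \ref{23} does not apply. There are two cases.
\begin{itemize}
\item[(L)] Some member of the class has a long vertex. A \emph{core} of a member is a set $I_0=\{x\}$ with $x$ long.
\item[(P)] No member has a long vertex. A \emph{core} is a pair $I_0=\{x,x'\}$ of parallel vertices.
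\end{itemize}
Let $\La$ be a member with a core. Put $e=e_{I_0}$, $E=e\La e$, $I'=I\setminus I_0$ and $\La'=\La_{I'}$. Put also $N=(1-e)\La e$, $N_y=e_yN$ and $N^*=e\La(1-e)\simeq DN$. In case (P) the spaces $U=\La(x,x')$ and $\La(x',x)$ are dual, and $E$ is the trivial extension of the Kronecker algebra.

Define a linear form on $\mZ^I$ by $\ell(a)=\frac12c(x,a)$ in case (L) and $\ell(a)=c(x,a)$ in case (P). By Proposition \ref{21} and the Cauchy--Schwarz inequality, every vertex satisfies $0\le\ell(y)\le2$. Moreover $\ell(y)=2$ if and only if $y-x$ lies in the radical of $c$. We call $y$ \emph{double} if $\ell(y)=2$ and \emph{single} if $\ell(y)=1$. The vertices of the core are double, and $\dim N_y=2\ell(y)$. Mutation relative to a set containing $I_0$ preserves $E$ and the form $\ell$.

The non-projective indecomposable $E$-modules are Kronecker modules. They are the syzygies $\Om^jS$ $(j\in\mZ)$ of the simple modules and the regular modules, which lie in homogeneous tubes. We call a gradable regular module of length $2$ a \emph{corner}, and write $S_\ka$ for the corners. Let $\Pi(M,M')$ denote the space of all homomorphisms, of any degree, that factor through a projective module. A direct calculation gives the following.
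\begin{itemize}
\item[(L)] As $\deg\al\ne\deg\be$, the only corners are $E/\al E$ and $E/\be E$. The space $\Pi(S_\ka,S_{\ka'})$ has dimension $1$ if $\ka\ne\ka'$, and is zero if $\ka=\ka'$.
\item[(P)] A corner is given by a \emph{point}, that is, a homogeneous line $\la\subset U$, and a \emph{sign}: $S_{\la+}=\la E$ and $S_{\la-}=e_xE/\la E$. The functor $\Om$ interchanges these two modules. The space $\Pi(S_\ka,S_{\ka'})$ has dimension $1$ if both the points and the signs differ, and is zero otherwise.
\end{itemize}

Let $\rho:\La'\to\End_EN$ be the action, and let $J=NN^*$, an ideal of $\La'$. Orthogonal complements are taken in $\La'$ with respect to $t$. Since $N^*\simeq\Hom_E(N,E)$, we have
\[
\Ker\rho=J^\perp,\qquad\rho(J)=\Pi(N,N).
\]

The next lemma is the source of all our inequalities. Here $\sHom$ denotes homomorphisms of all degrees modulo $\Pi$.

\begin{lemma}\label{31}
Let $X$ be a graded projective $\La$-module with top in $I'$, let $T$ be a graded $E$-module, and let $V=\sHom_E(Xe,T)$. Let $\pi$ be a degree zero projection of $V$ onto a graded subspace $V'$. Denote by $c_X$ and $c_T$ the dimensions of the spaces of operators on $V'$ of the form $v\mapsto\pi(vg)$ with $g\in\End X$, and $v\mapsto\pi(hv)$ with $h\in\End T$. Then $\dim V'\le c_X+c_T$.
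\end{lemma}
\begin{proof}
Let $T_*=\Hom_E(\La e,T)$, let $T_!$ be its submodule generated by $T_*e=T$, and let $\bar X=X/Xe\La$. Then $(T_*/T_!)e_y=\sHom_E(N_y,T)$, so $V=\Hom_\La(\bar X,T_*/T_!)$. For $v\in V$ of degree zero, pull back $T_*\to T_*/T_!$ along $v$ to get a graded extension
\[
0\to T_!\to M_v\to\bar X\to0.
\]
Here $T_!=M_ve\La$, and the map $M_v\to T_*$ is the canonical one. So $M_v\simeq M_w$ implies that $v$ and $w$ lie in one orbit of the graded automorphism group of $X$ and $T$.

Let $c_0$ be the sum of the dimensions of the degree zero parts of the two operator spaces. The tangent space of the orbit of $v\in V'_0$ consists of the vectors $hv-vg$. Its intersection with $V'_0$ lies in its image under $\pi$. So each orbit meets $V'_0$ in dimension at most $c_0$. Replace $X,T$ by $X^n,T^n$. By (N1) and tameness, $n^2(\dim V'_0-c_0)\le Cn$ for all $n$, so $\dim V'_0\le c_0$.

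Finally, apply this to $\bigoplus_{j=1}^LX\sh j$ and $\bigoplus_{j=1}^LT\sh j$. It gives $L\dim V'-O(1)\le L(c_X+c_T)$ for all $L$.
\end{proof}

\begin{lemma}\label{32}
Each $N_y$ is a direct sum of $\ell(y)$ corners, and every single vertex is short.
\end{lemma}
\begin{proof}
Take $X=e_y\La$, $T=\Om^jS$ and $V'=V$ in Lemma \ref{31}. The stable endomorphism ring of $T$ is $\Mk$, so $\dim\sHom(N_y,\Om^jS)\le5$ for all $j$ and $S$. The Betti numbers of the simple $E$-modules are unbounded, so $N_y$ has no summand $\Om^iS'$. Thus $N_y$ is regular, of length $2\ell(y)\le4$. We exclude two configurations by Proposition \ref{21}, applied to $\La_{I_0\cup\{y\}}$. Note that this algebra is determined by $E$ and $\La(y,y)$, with their forms $t$, and by the bimodule $N_y$.

First let $y$ be long and single. Exchanging $x$ and $y$ shows that $N_y$ is a corner over both local algebras. So in each of them one generator acts non-trivially on $N_y$ and the other acts as zero. Give these generators the second degrees $1$ and $-1$ respectively. Then $c_q(x,x)=c_q(y,y)=|1+q|^2$ and $|c_q(x,y)|=|1+q|$. The determinant is negative for $q\ne-1$ close to $-1$, a contradiction.

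Now let $N_y$ be indecomposable of length $4$. In case (P), $y$ is short. In case (L), $y$ is long, and $\Pi(N_y,N_y)$ is a two-dimensional space of maps from the top to the socle. Since $J(y,y)=e_yJe_y$ contains the socle of $\La(y,y)$, in both cases $\La(y,y)=\Mk e_y\oplus J(y,y)$. Moreover $J(y,y)$ is the quotient of $N_y\otimes_EDN_y=D\End_EN_y$ dual to $\Mk\oplus\Pi(N_y,N_y)$. So any second grading of $E$ and $N_y$ extends to $\La_{I_0\cup\{y\}}$.

In case (L) give $\al,\be$ the degrees $1,-1$. Then $c_q(x,x)=|1+q|^2$ and $|c_q(x,y)|=|1+q||1+q^2|$, so $c_q(y,y)\ge|1+q^2|^2$. But maps from the top to the socle have odd degree, so $c_{-1}(y,y)=0$, a contradiction. In case (P) we may assume that the top of $N_y$ is at $x$. Choose a homogeneous basis of $U$ whose elements act by the identity matrix and by a nilpotent matrix, and give them the degrees $0$ and $1$. Then
\[
c_q(y,x)=c_q(y,x')=c_q(x,x')=1+q,
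\]
and the diagonal entries are $2$. With $r=|1+q|^2$ the determinant is $(r-2)(r-4)$, which is negative for $2<r<4$.
\end{proof}

Write $N=\bigoplus_\ka W_\ka\otimes S_\ka$. Passing to the quotient of $\End_EN$ by its radical makes each multiplicity space $W_\ka$ a left $\La'$-module. Let $G$ be the image of $\La'$ in $\prod_\ka\End W_\ka$, and let $K$ be the kernel. For a vector $m=(m_y)_{y\in I'}$ with non-negative entries put
\[
g(y,z)=\dim G(y,z),\quad g(m)=\sum_{y,z}g(y,z)m_ym_z,\quad n_\ka=\sum_ym_y\dim e_yW_\ka.
\]
In case (P) let $n_+$ be the sum of the $n_\ka$ over the corners of sign $+$.

\begin{lemma}\label{33}
We have
\begin{equation}\label{e31}
g(m)\ge\tfrac12\sum_\ka n_\ka^2 .
\end{equation}
In case (P) we also have the following inequality, and the one with the signs exchanged:
\begin{equation}\label{e32}
g(m)\ge\tfrac14n_+^2+\tfrac12\sum_\la n_{\la-}^2 .
\end{equation}
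\end{lemma}
\begin{proof}
We may assume that the $m_y$ are even integers. For each corner $\ka$ with top $S$, let $T_\ka=\bigoplus_{j=1}^L\Om^{2j}S$. As $\Om^2S_\ka\simeq S_\ka$, each space $\sHom(S_\ka,\Om^{2j}S)$ is a line. For $i\ne j$, the maps $\Om^{2i}S\to\Om^{2j}S$ and $\Om^{2j}S\to\Om^{2i}S$ cannot both act non-trivially on these lines. Otherwise a composite would be stably non-zero, hence invertible. So $\End T_\ka$ acts on $\sHom(S_\ka,T_\ka)$ through a space of dimension at most $L(L+1)/2$.

Take $X=\bigoplus(e_y\La)^{Lm_y}$ and $T=\bigoplus T_\ka^{n_\ka}$. Let $V'$ be the sum over $\ka$ of the stable homomorphisms from the $\ka$-part of $Xe$ to $T_\ka^{n_\ka}$, and let $\pi$ be the obvious projection. The radical of $\End S_\ka$ acts as zero on each of the lines, so $\End X$ acts on $V'$ through $G$. Lemma \ref{31} gives
\[
L^2\sum n_\ka^2\le L^2g(m)+\tfrac12L(L+1)\sum n_\ka^2 .
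\]
Letting $L\to\infty$ proves \eqref{e31}.

For \eqref{e32}, replace the summands of $T$ that belong to the corners of sign $+$ by $S^{Ln_+/2}$, where $S$ is their common top. Include in $V'$ all maps to this module from the part of $Xe$ of sign $+$. This contributes $L^2n_+^2/2$ to $\dim V'$ and $L^2n_+^2/4$ to $c_T$.
\end{proof}

\begin{defin}
Take finitely many finite linearly ordered sets, called \emph{threads}, whose elements are called \emph{ends}. Choose some disjoint pairs of ends, each declared either \emph{glued} or \emph{twins}. Twins must be consecutive ends of one thread. Form the product of the algebras of upper triangular matrices indexed by the threads. The \emph{thread algebra} is its subalgebra defined by two conditions: the diagonal entries at glued ends are equal, and the entry between twins is zero.
\end{defin}

A thread algebra without twins is gentle, with arrows joining consecutive ends (cf.\ \cite{bud}). \emph{Every thread algebra degenerates to a gentle one.} Indeed, for twins $h<h'$ conjugate by $1+\tau^{-1}E_{hh'}$, where $E_{hh'}$ is the matrix unit, and let $\tau\to0$. The span of $E_{hh}$ and $E_{h'h'}$ tends to the span of $E_{hh}+E_{h'h'}$ and $E_{hh'}$, so the twins become glued.

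\begin{prop}\label{34}
The algebra $G$ is a thread algebra whose threads are bases of the spaces $W_\ka$. A double vertex of $I'$ has two glued ends, and a single vertex has one end.
\end{prop}
\begin{proof}
Choose a basis of each $W_\ka$ adapted to the idempotents and to a composition series. Call its elements ends. Then $\rad G$ is strictly upper triangular, and $y$ has $\ell(y)$ ends. Let $p(y,z)$ be the number of pairs consisting of an end of $y$ and an end of $z$ in the same corner. For $y\ne z$ the number
\[
\delta(y,z)=p(y,z)-g(y,z)-g(z,y)
\]
is non-negative. It vanishes if and only if $G$ contains all the upper matrix units between these ends. The number $d_y=2g(y,y)-p(y,y)$ equals $1$ for single $y$. For double $y$ it is at most $0$, with equality if and only if $G(y,y)$ is as large as possible. Inequality \eqref{e31} says that
\[
\sum_yd_ym_y^2-\sum_{y\ne z}\delta(y,z)m_ym_z\ge0\quad\text{for all }m\ge0,
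\]
where the second sum is over ordered pairs. Hence $d_y=0$ and $\delta(y,z)=0$ whenever $y$ is double. Taking $m$ equal to $1$ at three single vertices shows that each single $y$ has $\delta(y,z)\ne0$ for at most one $z$. The ends of such $y$ and $z$ are consecutive, since an end between them would give the missing matrix unit as a product. They are the twins.
\end{proof}

For distinct single vertices we write $y<z$ if $G(y,z)\ne0$. This is a partial order, and two single vertices in one corner are incomparable only if they are twins.

\section{A normal form}\label{s4}

We have $J\subseteq K$ and $J^\perp\subseteq K$, which gives a chain of ideals
\[
\La'\supseteq K\supseteq J\supseteq J\cap J^\perp\supseteq K^\perp .
\]
Here $\La'/K=G$, $J/(J\cap J^\perp)\simeq\Pi(N,N)$ and $K^\perp\simeq DG$. Therefore, with $\varpi(y,z)=\dim\Pi(N_z,N_y)$,
\begin{equation}\label{e42}
c(y,z)\ge g(y,z)+g(z,y)+\varpi(y,z),
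\end{equation}
and equality implies $K(y,z)=J(y,z)$. We now choose a member of the class for which $K=J$. In case (P) we say that a point \emph{occurs} if some end lies in one of its two corners.

\begin{prop}\label{41}
There is a member of the class, with a core, such that $\ell(y)>0$ for all $y$ and $K=J$. In case (P) we may assume in addition that if three or more points occur, then:
\begin{enumerate}
\item every double vertex of $I'$ has $N_y\simeq S_{\la+}\oplus S_{\la-}$ for some $\la$;
\item at a point that carries no double vertex, all ends have sign $+$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} Choose a member and a core with the largest possible number of double vertices. If $\ell$ vanishes at some vertex, mutate relative to $F=\{y\mid\ell(y)>0\}$. By connectedness $s_y\ne0$ for some $y\notin F$, and then $\ell(y')=\ell(s_y)>0$. Repeating this, we make $\ell$ positive at all vertices without losing double ones. Call such a member with its core \emph{maximal}. Let $\Delta\supseteq I_0$ be its set of double vertices.

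\emph{Step 2. If $z\in I'$ is double, equality holds in \eqref{e42} for $(y,z)$ and for $(z,y)$.} By Proposition \ref{34} the right side is $p(y,z)+\varpi(y,z)$, and the left side is $c(y,x)$. In case (L) both equal $2\ell(y)$.

In case (P) we have $c(y,z)=\ell(y)$. So it suffices to show that each end of $y$ contributes at least $1$ to $p(y,z)+\varpi(y,z)$. Inequality \eqref{e42} for $(z,z)$ leaves two possibilities. If $N_z\simeq S_{\la+}\oplus S_{\la-}$, every end contributes exactly $1$. Otherwise the two ends of $z$ have the same sign, say $+$, and different points $\la\ne\mu$. An end at $\la$ or $\mu$ then contributes $1$. An end at a third point contributes $0$ if its sign is $+$, and $2$ if its sign is $-$.

In this second situation the form $g(m)-\frac14n_+^2$ is non-negative by \eqref{e32}, and its coefficient of $m_z^2$ is zero. So its coefficient of $m_ym_z$ is non-negative. This says that $p(y,z)$ is at least the number of ends of $y$ of sign $+$. Hence all these ends lie at $\la$ or $\mu$, and equality follows. No end can then contribute $2$, so only the points $\la,\mu$ occur. This also proves (1).

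\emph{Step 3. If $y,z$ are single and $K(y,z)\ne J(y,z)$, then they are parallel.} We have $y\ne z$, since both $K(y,y)$ and $J(y,y)$ are the socle. If $G(y,z)\ne0$, then $c(y,z)\ge2$, as required. If $G(y,z)=0$, mutate relative to $F=I_0\cup\{z\}$. The top of $N_y$ is not reached through $z$, so $s_y=x_0+kz$ with $x_0\in I_0$ and $k=\dim\La(y,z)/J(y,z)\ge1$. Then $\ell(y')=k+1$. Thus $k=1$ and $y'$ is double, so $z-y$ lies in the radical of $c$.

\emph{Step 4. Parallel single vertices can be removed.} Let $y\ne z$ be single, and suppose that $\La(y,z)$ is not contained in the ideal generated by $e_\Delta$. Then $y<z$. Otherwise mutate relative to $\Delta\cup\{z\}$. The top $s_y$ contains $z$, and it contains a double vertex because $G(y,z)=0$. So $\ell(y')\ge2$, contrary to maximality.

Now suppose that there are parallel single vertices. Among the single vertices that have a parallel partner, choose $z$ maximal for the order $<$, and let $y$ be a partner. Put $Z=\{w\text{ single}\mid w\ge z\}$; then $y\notin Z$. Mutate relative to $I\setminus Z$. By the previous paragraph, for $w\in Z$ the top $s_w$ consists of double vertices. As $0\le\ell(w')\le2$, it is exactly one double vertex. So $w'$ is single, the new member is maximal, and
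\[
c(w',v)=c(x,v)-c(w,v)\qquad(w\in Z,\ v\notin Z\text{ single}).
\]
The values of $c$ on pairs inside $Z$, and on pairs outside $Z$, do not change.

In case (P) this gives $c(z',y)=-1$, which is absurd. So no maximal member has parallel single vertices.

In case (L) it gives $c(z',y)=0$, so one parallel pair disappears. A new one could arise only from $w\in Z$ and $v\notin Z$ with $c(w,v)=0$. By \eqref{e42} such $w$ and $v$ are twins. If $w>z$, then also $v>z$, which is impossible. If $w=z$, then $c(y,v)=0$ as well, so $v$ would be a twin of both $y$ and $z$. Thus the number of parallel single pairs decreases, and we reach a maximal member without any.

For such a member Steps 2 and 3 give $K=J$.

\emph{Step 5.} In case (P) choose a maximal member with the largest number of single vertices of sign $+$. Suppose that a point $\la$ carries no double vertex, and that the set $Z$ of vertices in the corner $\la-$ is not empty. For $w\in Z$ and $v\in I'\setminus Z$ we have $G(w,v)=0$, so $\La(w,v)=J(w,v)$. Hence mutation relative to $I\setminus Z$ replaces $N_w=S_{\la-}$ by $\Om S_{\la-}=S_{\la+}$. This contradicts our choice and proves (2).
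\end{proof}

\section{Degenerations}\label{s5}

Let $\La$ be as in Proposition \ref{41}. Then $J^\perp=K^\perp\subseteq J$. Define a decreasing filtration of $\La$ by giving the following subspaces the indicated weights.
\[
\begin{array}{c|c|c|c|c}
0&1&2&3&4\\\hline
E,\ \La'&N,\ N^*&\rad E,\ J&\rad N,\ \rad N^*&\soc E,\ J^\perp
\end{array}
\]
The radicals of $N$ and $N^*$ are taken over $E$, and they coincide with the socles. The \emph{datum} of $\La$ consists of the algebra $E$, the thread algebra $G$ with its modules $W_\ka$, and the corners $S_\ka$.

\begin{lemma}\label{51}
This filtration is multiplicative, so $\La$ degenerates to $\gr\La$. The algebra $\gr\La$ depends only on the datum.
\end{lemma}
\begin{proof}
The part of weight at least $i$ is the orthogonal complement of the part of weight at least $5-i$. So we must check that $t(abc)=0$ whenever the weights of $a,b,c$ have sum greater than $4$. This is clear if all three factors lie in $E$. If one factor lies in $N$ and one in $N^*$, it follows from
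\[
JN\subseteq\rad N,\quad J\rad N=0,\quad J^\perp N=0,\quad t(\rad N\cdot\rad N^*)=0,
\]
and the corresponding relations for the action of $\rad E$ and $\soc E$. If all factors lie in $\La'$, we need $t(JJ^\perp)=0$ and $t(J^3)=0$. The second holds because $J^3=(JN)(N^*J)\subseteq\rad N\cdot\rad N^*$.

As a space,
\[
\gr\La=E\oplus\gr N\oplus D\gr N\oplus G\oplus\Pi\oplus DG,
\]
where $\gr N=\bigoplus W_\ka\otimes S_\ka$ and $\Pi=\Pi(N,N)$ is a space of maps from the top of $N$ to its socle. The multiplication is determined by the values $t(abc)$ with weights of sum $4$. These are given by the multiplications of $E$ and $G$, the actions of $E$, $G$ and $\Pi$ on $\gr N$, the actions of $G$ on $\Pi$, and the pairing on $\Pi$. The last is $t(nn^*a)=t(n^*\rho(a)n)$ for $n\in N$, $n^*\in N^*$, $a\in J$. All of these depend only on the datum.
\end{proof}

\begin{prop}\label{52}
In case (L), and in case (P) if at most two points occur, $\gr\La\simeq T(B)$ for a thread algebra $B$.
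\end{prop}
\begin{proof}
In case (L), with corners $\ka,\ka'$, concatenate the ends into the one thread $(x,W_\ka,x,W_{\ka'})$. In case (P), with points $\la\ne\mu$, form the two threads
\[
(x,W_{\la+},x',W_{\mu-}),\qquad(x,W_{\mu+},x',W_{\la-}).
\]
Glue the two ends of each core vertex, and keep the glued pairs and twins of $G$. Let $B$ be the resulting thread algebra.

The algebra $T(B)$ has a basis consisting of the idempotents $e_y$, the socle elements $\sigma_y$, and one element $b_{hh'}$ for each ordered pair of distinct ends of one thread that are not twins. Regard the threads as cyclically ordered, and $b_{hh'}$ as the path from $h$ to $h'$. Paths multiply by concatenation, and a full turn from an end of $y$ is $\sigma_y$. The product is zero if the paths do not meet at a common end, if it makes more than a full turn, or if it joins twins.

Give $\sigma_y$ weight $4$. Give $b_{hh'}$ weight $2i+j$, where $i$ is the number of core ends strictly inside the path and $j$ is the number of core ends among $h,h'$. This is a grading of $T(B)$. The subalgebra at the core is $E$. For an end $h$ in $W_\ka$, the two paths from $h$ to core ends span $S_\ka$. The part of weight $0$ outside the core is $G$. The elements of positive weight outside the core are exactly those that factor through it, so $K=J$. Hence $T(B)$ has the same datum as $\La$, and the grading splits its filtration. By Lemma \ref{51}, $\gr\La\simeq\gr T(B)\simeq T(B)$.
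\end{proof}

\begin{theorem}\label{53}
The class of a connected tame $1$-symmetric algebra contains one of the following:
\begin{enumerate}
\item $T(C)$ with the standard grading, where $C$ is hereditary of Dynkin type or canonical of domestic or tubular type;
\item an algebra that degenerates to $T(B)$ with $B$ gentle.
\end{enumerate}
\end{theorem}
\begin{proof}
A degeneration of algebras induces one of their trivial extensions. So in (2) it suffices to reach $T(B)$ for a thread algebra $B$. By Propositions \ref{23} and \ref{52}, it remains to consider case (P) with at least three points. By Proposition \ref{41}(1), $G$ is then a product of algebras $G_\la$ indexed by the points.

Put $w_\la=1$ if $\la$ carries a double vertex or twins. Otherwise $\la$ carries a chain of $p_\la-1\ge1$ single vertices of sign $+$, and we put $w_\la=1-1/p_\la$. At each point choose one double vertex if there is one, otherwise one pair of twins if there is one, and otherwise the whole chain. Give the chosen vertices at $\la$ equal multiplicities, such that $n_{\la+}=w_\la$, and give all others multiplicity zero. In each of the three situations $\la$ contributes $w_\la/2$ to $g(m)-\frac12\sum n_{\la-}^2$. So \eqref{e32} gives
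\[
\sum_\la w_\la\le2 .
\]

Suppose that all $w_\la<1$. Since $U$ has three homogeneous lines, it is concentrated in one degree. Shift the vertices so that $U$ and the tops of all $N_y$ lie in degree $0$. Then $G$ lies in degree $0$ and $\Pi=0$, so $J=J^\perp\simeq DG$ lies in degree $1$. Thus $\La$ is concentrated in degrees $0$ and $1$, and $\La=T(\La_0)$. The algebra $\La_0$ has one arm from $x$ to $x'$ for each point $\la$. This arm passes through the $p_\la-1$ vertices of the chain, and its composite spans $\la\subset U$. So $\La_0$ is a canonical algebra, and $\sum(1-1/p_\la)\le2$ says that it is domestic or tubular.

Suppose that $w_\mu=1$ for some $\mu$. Then there are exactly two other points $\la_1,\la_2$, and each carries just one vertex, which is single of sign $+$. In the datum replace $\la_2$ by a variable $\la\in\mP(U)\setminus\{\mu\}$. The spaces $\Pi$ between $S_{\la+}$ and the other corners present have constant dimension. So the formulas of Lemma \ref{51} define a family of algebras over this affine line. For $\la\ne\la_1$, an automorphism of $E$ fixes $\la_1$ and $\mu$ and takes $\la_2$ to $\la$, so the fibre is $\gr\La$. At $\la=\la_1$ the two vertices are twins in one corner, and only two points occur. By the proof of Proposition \ref{52} this fibre is $T(B)$ for a thread algebra $B$.
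\end{proof}

\section{Derived tame algebras and their families}\label{s6}

\begin{theorem}\label{61}
For a connected finite dimensional algebra $A$ over an algebraically closed field, the following conditions are equivalent.
\begin{enumerate}
\item $A$ is derived tame.
\item $T(A)$ is tame as an ungraded algebra.
\item At least one of the following holds:
\begin{enumerate}
\item $A$ is derived equivalent to a hereditary algebra of Dynkin or Euclidean type, or to a tubular canonical algebra;
\item $T(A)$ is derived equivalent to an algebra that degenerates to the trivial extension of a gentle algebra.
\end{enumerate}
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $A$ is basic.

$(1)\Rightarrow(3)$. By Proposition \ref{12}, Theorem \ref{53} applies to $T(A)$. Its second alternative is (b). In the first, the graded stable category of $T(A)$ is equivalent to $D^b(\mathrm{mod}\,C)$, and $D^b(\mathrm{mod}\,A)$ embeds fully in it. So the Ext groups between simple $A$-modules vanish in high degrees. Hence $A$ has finite global dimension and the embedding is an equivalence. A domestic canonical algebra is derived equivalent to a hereditary algebra of Euclidean type, so (a) holds.

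$(3)\Rightarrow(2)$. As in Section \ref{s2}, derived equivalence of symmetric algebras preserves tameness. In case (a), $T(A)$ is derived equivalent to $T(C)$ for one of the listed algebras $C$ \cite{ri1}. This algebra is tame by \cite{ta} for hereditary $C$ and by \cite{ns} for tubular $C$. In case (b), the trivial extension of a gentle algebra is special biserial \cite{sch}, hence tame \cite{ww}. An algebra that degenerates to a tame one is tame \cite{ge1}.

$(2)\Rightarrow(1)$. This follows from Lemma \ref{11} and Proposition \ref{12}.
\end{proof}

A \emph{family of algebras} over a variety $X$ is a sheaf $\kA$ of $\mathcal O_X$-algebras that is locally free of finite rank. We use Drozd's theorem \cite[Theorem 3.1]{dr}: for every $\fB$ the function $x\mapsto\pam(\fB,\kA(x))$ is upper semi-continuous.

\begin{theorem}\label{62}
For every family of algebras $\kA$ over a variety $X$, the set of points $x$ such that $\kA(x)$ is derived tame is open.
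\end{theorem}
\begin{proof}
Let $W$ be the set of points with derived wild fibre. Let $Y$ be an irreducible component of its closure, so that $W\cap Y$ is dense in $Y$. Let $A$ be the generic fibre over $Y$, extended to the algebraic closure $\mathbb K$ of $\Mk(Y)$.

Suppose that $A$ is derived tame. Apply Theorem \ref{61} over $\mathbb K$ to its blocks. We get a tilting complex over $T(A)$ whose endomorphism algebra is a product of algebras of two kinds. Those of the first kind are $T(C)$, with $C$ hereditary of Dynkin or Euclidean type or tubular canonical. Those of the second kind degenerate to $T(B)$, with $B$ gentle and therefore defined over the prime field.

All these data are defined over a finitely generated subalgebra $R\subset\mathbb K$ that contains the coordinate ring of an affine open subset of $Y$. So are the finitely many cones and summands showing that the complex generates. After localizing $R$, the cohomology of the endomorphism complex is free and commutes with specialization, and the parameters of the canonical algebras stay distinct. Degenerating to a given algebra is a constructible condition, so after a further localization it also holds at all points of $\operatorname{Spec}R$.

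The image of $\operatorname{Spec}R$ contains a dense open subset of $Y$. For $x$ in this subset $T(\kA(x))$ is tame, by the proof of $(3)\Rightarrow(2)$, and so $\kA(x)$ is derived tame. This contradicts the density of $W\cap Y$.

Thus $A$ is derived wild, and \eqref{e11} fails for $A$ and some $\fB$. The number of parameters is defined by dimensions of fibres, so \eqref{e11} fails for the same $\fB$ on a dense open subset of $Y$. By semi-continuity it fails on all of $Y$. Hence $Y\subseteq W$, and $W$ is closed.
\end{proof}

\begin{corol}\label{63}
For every $r$ there is a finite set $\mathfrak B_r$ of sequences such that a $\Mk$-algebra $A$ of dimension $r$ is derived tame if and only if $\pam(\fB,A)\le|\fB|r$ for all $\fB\in\mathfrak B_r$.
\end{corol}
\begin{proof}
Apply the last proof to the universal family over the variety of algebras of dimension $r$, and take one $\fB$ for each irreducible component of $W$.
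\end{proof}

\begin{rmk}
Theorem \ref{61} identifies the derived tame algebras, but it does not give pairwise inequivalent normal forms. In case (b) we determine $\gr\La$ and not the deformation parameters of $\La$ itself. The proof of Corollary \ref{63} also gives no explicit bound for the sequences in $\mathfrak B_r$.
\end{rmk}

\end{document}
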